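\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newtheorem{exa}{Example}[section]

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Qbar{\overline{\mathbb Q}}
\def\D{\mathcal D}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\Gal{\operatorname{Gal}}

\begin{document}

\title{No isolation by accident}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dehn surgery on some cusps of a hyperbolic $3$--manifold sometimes leaves the
shape of another cusp unchanged. We show that the long surgeries which do
this, or which satisfy any other algebraic condition, form finitely many
{\em diagonal families}, in which slopes are either frozen or matched by
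similarities of the cusp tori. There is no hypothesis on the number or the
shapes of the cusps. Diagonal families also account for every linear relation
among the scissors congruence classes of the filled manifolds. In particular,
an $r$--dimensional subspace of the scissors congruence group contains at most
$C(V,r)$ hyperbolic $3$--manifolds of volume at most $V$. Finally, away from
finitely many proper diagonal families, the field generated by a cusp shape
has bounded index in the invariant trace field unless the cusp is isolated.
\end{abstract}

\maketitle

\section{Isolation phenomena}
\subsection{Definition}

Throughout, $M$ is a complete oriented hyperbolic $3$--manifold of finite
volume. We allow it to have finitely many components, so that one statement
can compare several manifolds. Choose some of its cusps $c_1,\dots,c_n$; the
others always stay complete. A {\em slope} on $c_j$ is a primitive vector in
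$H_j=H_1(c_j;\Z)$. A {\em surgery} is a tuple $s=(s_1,\dots,s_n)$ in which
$s_j$ is a slope on $c_j$ or the symbol $\infty$, meaning no filling. The
filled manifold is $M(s)$. A surgery is {\em long} if its slopes are longer
than a constant depending on $M$, which is fixed in \S\ref{ss:X}. Long
surgeries are hyperbolic.

The following notion is due to Neumann and Reid \cite{NR93}.

\begin{defn}
An unchosen cusp $c_0$ is {\em geometrically isolated} from $c_1,\dots,c_n$ if
it has the same shape in $M(s)$ for every long surgery $s$.
\end{defn}

Isolation can be forced by a rigid totally geodesic surface or by a rotational
symmetry. Calegari \cite{Cal} found further examples, using mutation and
Napoleon's theorem. He also pointed out that for $n\ge2$ the shape of $c_0$ is
always constant along a complex hypersurface of generalized surgeries, and that
nothing obliges this hypersurface to contain integral ones. He speaks of an
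{\em isolation phenomenon} when a holomorphic curve in it contains infinitely
many. Families of this kind also arise in the study of hidden symmetries of
knot complements \cite{CDH,Mon}.

When $n=1$, infinitely many surgeries with the same shape force isolation,
because the shape is a holomorphic function of one variable. When $n\ge2$ the
problem is arithmetic. The closest earlier work is that of Jeon, who showed
that Dehn surgeries have bounded height \cite{J1,J2} and brought the theory of
unlikely intersections to bear on the holonomies of core geodesics. The
strongest results we know describe when two surgeries have the same product of
core holonomies, for two cusps \cite{J3}, or for more cusps under a restriction
on their shapes \cite{AJ}.

In this paper we determine the form of every isolation phenomenon, and of every
other algebraic coincidence between long surgeries. The main point is that the
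Galois conjugates of a long surgery spread out along a locus of generalized
surgeries which passes through the complete structure. This lets us treat
scissors congruence as well, although it is not an algebraic condition.

\subsection{Diagonal families}

\begin{defn}
A {\em diagonal family} is specified as follows. Some of the chosen cusps are
{\em frozen}, and each of these is given a fixed long slope or $\infty$. The
rest are partitioned into {\em blocks}. For each block $B$ we are given
orientation--preserving isomorphisms
$$A_j:\Q^2\longrightarrow H_j\otimes\Q\qquad(j\in B)$$
such that each $A_iA_j^{-1}$ is a similarity, for the Euclidean structures
which the cusps have once the frozen slopes are filled. The family consists of
all long surgeries which have the given frozen entries and satisfy
$$s_j=A_j\sigma_B\qquad(j\in B)$$
for some vectors $\sigma_B\in\Q^2$. It is {\em proper} if it has a frozen cusp
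or a block with more than one element.
\end{defn}

Thus each block carries one free slope. A single surgery is a diagonal family
in which every cusp is frozen. There are countably many diagonal families.

\begin{exa}
Suppose a cyclic group of order $3$, $4$ or $6$ acts on $M$ by isometries,
rotating $c_0$ faithfully and permuting the chosen cusps freely. The invariant
choices of long slopes form a diagonal family whose blocks are the orbits, and
$c_0$ stays hexagonal or square along it. In Napoleon's $3$--manifold
\cite{Cal}, the cusp $c_3$ stays hexagonal along the two diagonal families
$(s_1,\infty)$ and $(\infty,s_2)$.
\end{exa}

Fix an ideal triangulation of $M$. An {\em algebraic condition} on a long
surgery is a system of polynomial equations, with complex coefficients, in its
simplex parameters. For instance, one may prescribe the shape of a cusp, ask
two cusps to have the same shape, or impose a polynomial relation on squares of
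traces.

\begin{thm}\label{thm:A}
The long surgeries on $M$ which satisfy a given algebraic condition form a
finite union of diagonal families.
\end{thm}

Call two cusps {\em commensurable} if their tori have finite covers which are
related by an orientation--preserving similarity.

\begin{cor}\label{cor:iso}
Suppose that $c_0$ has the same shape along a sequence of surgeries which fill
all of $c_1,\dots,c_n$ along slopes tending to infinity. Then a subsequence
lies in a diagonal family, without frozen cusps, along which this shape is
constant. If $c_j$ is commensurable with no other chosen cusp, then $c_0$ is
isolated from $c_j$. If no two chosen cusps are commensurable, then $c_0$ is
isolated from $c_1,\dots,c_n$.
\end{cor}

\begin{cor}\label{cor:shape}
For every $V$ there is a constant $C(V)$ such that, for each shape, the number
of hyperbolic $3$--manifolds of volume at most $V$ with a cusp of that shape is
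either infinite or at most $C(V)$.
\end{cor}

\subsection{Cusp fields}

The shape $\tau$ of a cusp of a manifold $N$ generates a subfield $\Q(\tau)$ of
the invariant trace field $k(N)$; see \cite{NR92}. Isolation keeps the cusp
field fixed while the trace field grows. The next theorem is a converse.

\begin{thm}\label{thm:C}
Suppose that $M$ is connected and that $c_0$ is not isolated from any one of
the cusps $c_j$. Let $\tau(s)$ be the shape of $c_0$ in $M(s)$. Then the degree
$[k(M(s)):\Q(\tau(s))]$ is bounded on the long surgeries outside some finite
union of proper diagonal families.
\end{thm}

\subsection{Mutation and scissors congruence}

The {\em Bloch invariant} $\beta(N)$ is the sum of the simplex parameters of $N$
in the Bloch group \cite{NY}. We always tensor with $\Q$. This invariant
determines the volume, and the Chern--Simons invariant up to torsion. If
$\overline N$ is the mirror image of $N$, then $\beta(N)+\beta(\overline N)$
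may be identified with the scissors congruence class of $N$; see \cite{N98}.

Mutation preserves the Bloch invariant \cite{N11}, and one may ask, as in
\cite{Cal}, when a coincidence of this kind survives surgery. Isolation is
another source of relations.

\begin{exa}
Suppose that thrice--punctured spheres which miss $c_1$ and $c_2$ separate these
cusps from each other. The two sides deform independently, so
$$\beta(M(s_1,s_2))+\beta(M(s_1',s_2'))=\beta(M(s_1,s_2'))+\beta(M(s_1',s_2)).$$
This relation holds along a diagonal family on four copies of $M$.
\end{exa}

All linear relations come in such families, even if their coefficients are
allowed to depend on the surgery. Let $M_1,\dots,M_r$ be the components of $M$,
and let $M_{i(j)}$ be the one which contains $c_j$.

\begin{thm}\label{thm:B}
There are finitely many pairs $(\D,\Lambda)$, each consisting of a diagonal
family and a subspace of $\Q^r$, such that a long surgery $s$ and a vector
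$\lambda\in\Q^r$ satisfy
\begin{equation}\label{eq:rel}
\sum_{i=1}^r\lambda_i\,\beta(M_i(s))=0
\end{equation}
if and only if $s\in\D$ and $\lambda\in\Lambda$ for one of the pairs. Moreover,
\begin{equation}\label{eq:bal}
\sum_{j\in B}\frac{\lambda_{i(j)}}{\det A_j}=0
\end{equation}
for every block $B$ of $\D$ and every $\lambda\in\Lambda$.
\end{thm}

Here $\det A_j>0$ is computed using an oriented basis of $H_j$.

\begin{cor}\label{cor:sc}
For all $V$ and $r$ there is a constant $C(V,r)$ such that a $\Q$--subspace of
dimension $r$ in the scissors congruence group contains the classes of at most
$C(V,r)$ hyperbolic $3$--manifolds of volume at most $V$.
\end{cor}

\begin{cor}\label{cor:one}
Let $M$ be connected, with one chosen cusp, whose shape lies in neither
$\Q(\sqrt{-1})$ nor $\Q(\sqrt{-3})$. For every $r$ there is a constant $L$ such
that, if $s_1,\dots,s_r$ are pairwise non--parallel slopes longer than $L$, then
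$\beta(M),\beta(M(s_1)),\dots,\beta(M(s_r))$ are linearly independent.
\end{cor}

\begin{rmk}
Thurston \cite[Question 23]{Th} asked for a proof that hyperbolic volumes are
not all rationally related. The last two corollaries are strong forms of this
statement for scissors congruence classes and Bloch invariants. We prove nothing
about linear independence of the volumes themselves; Corollary \ref{cor:sc}
would transfer to them under the conjecture that volume determines the scissors
congruence class \cite{N98}. Our constants are not effective. Also, the theorems
give the form of the families, but do not assert that each has a topological
cause.
\end{rmk}

\section{Galois conjugates of a surgery}

\subsection{Simplex parameters and holonomy}\label{ss:X}

We recall the deformation theory of Thurston and Neumann--Zagier; see
\cite{NZ,PP}. Triangulate $M$ by subdividing its Epstein--Penner decomposition,
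allowing flat simplices. Consider the solutions of the edge equations which keep
the unchosen cusps complete. Take the component which contains the deformations
of the complete structure, normalize it, and remove a proper closed subset. This
gives a smooth irreducible variety $X$ of dimension $n$, defined over $\Qbar$,
with an algebraic point $x_0$ representing the complete structure. The simplex
parameters $z_a$ are regular functions on $X$ which omit $0$ and $1$, and we
arrange that the shapes of the unchosen cusps are regular too. If $M$ is
disconnected, $X$ is a product, to which a closed component contributes a point.

Put $H=\bigoplus_jH_j$ and $H_\R=H\otimes\R$. The derivative of the holonomy
gives a homomorphism $\gamma\mapsto\chi_\gamma$ from $H$ to the invertible
regular functions on $X$, with $\chi_\gamma(x_0)=1$. On a small ball $U$ about
$x_0$, let $\ell_\gamma$ be the logarithm of $\chi_\gamma$ which vanishes at
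$x_0$. Put $\omega_\gamma=d\chi_\gamma/\chi_\gamma$. We extend $\ell_\gamma$,
$\omega_\gamma$ and $\log|\chi_\gamma|$ linearly to $\gamma\in H_\R$. The last
two are defined on all of $X$.

Let $m_j,l_j$ be an oriented basis of $H_j$. The functions $u_j=\ell_{m_j}$ are
coordinates on $U$, and $\ell_{l_j}=u_j\tau_j$, where $\tau_j$ is holomorphic,
is never real, and is the shape of $c_j$ wherever $u_j=0$. Consequently:
\begin{itemize}
\item[$(*)$] The map $\gamma\mapsto\omega_\gamma(x_0)$ is a real linear
isomorphism from $H_\R$ to $T^*_{x_0}X$. It takes $H_j\otimes\R$ to a complex
line, and induces on it the conformal structure of the cusp.
\end{itemize}
We use $(*)$ to regard $H_\R$ as a complex vector space. We shrink $U$ so that
$\omega_{\gamma_1},\dots,\omega_{\gamma_n}$ are independent at every point of
$U$, for all nonzero $\gamma_j\in H_j\otimes\R$, and so that the shapes of the
unchosen cusps stay in a compact subset of the upper half plane.

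If each $s_j$ is $\infty$ or a sufficiently long vector of $H_j\otimes\R$, there
is a unique $x(s)\in U$ with
$$\ell_{s_j}=2\pi i\ \text{ if }s_j\ne\infty,\qquad u_j=0\ \text{ if }s_j=\infty.$$
This point is continuous in $s$ and real analytic in the finite entries. When
$s$ is a surgery, it describes the hyperbolic structure of $M(s)$. We fix the
meaning of {\em long} so that all of this holds.

If some entries of $s$ are frozen, the corresponding equations cut out a smooth
piece of a subvariety of $X$, defined over $\Qbar$. Based at the partially filled
manifold, this subvariety again satisfies $(*)$ for the remaining cusps. We use
its smooth locus as the variety $X$ of the partially filled manifold.

Finally, by the theorem of J\o rgensen and Thurston \cite[Chapter E]{BP}, the
hyperbolic $3$--manifolds of volume at most $V$ are long surgeries on finitely
many manifolds of volume at most $V$.

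\subsection{Points of small height}

For $x\in X(\Qbar)$ and $\gamma\in H$, let $h_x(\gamma)$ be the absolute
logarithmic Weil height of $\chi_\gamma(x)$. This extends to a seminorm $h_x$ on
$H_\R$. Fix a Euclidean norm on $H_\R$, and put
$h(x)=\max_{|\gamma|\le1}h_x(\gamma)$.

Let $Y\subset X$ be an irreducible subvariety of dimension $d\ge1$, defined over
$\Qbar$, with smooth locus $Y^\circ$. A sequence in $Y(\Qbar)$ is {\em generic}
if each proper closed subvariety of $Y$ contains only finitely many of its terms.
Fix a non--real number field $K\subset\C$ over which $X$, $Y$, $x_0$ and the
regular functions of \S\ref{ss:X} are defined. The {\em orbit} of an algebraic
point is its orbit under $\Gal(\Qbar/K)$, with the uniform probability measure.

We use the height inequality and the equidistribution theorem of Yuan and Zhang
\cite[\S\S5.3--5.4]{YZ}, in the following form.

\begin{thm}[Yuan--Zhang]\label{thm:YZ}
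Let $\overline L$ be a nef adelic line bundle on the quasi--projective variety
$Y^\circ$ whose geometric degree $\widetilde L^d$ is positive.
\begin{enumerate}
\item For any adelic line bundle $\overline L'$ there are $\epsilon,C>0$ such that
$h_{\overline L}\ge\epsilon h_{\overline L'}-C$ on the algebraic points of a
nonempty Zariski open set.
\item If $\overline L^{d+1}=0$, and $x_k$ is a generic sequence with
$h_{\overline L}(x_k)\to0$, then the orbits of $x_k$ converge weakly on
$Y^\circ(\C)$ to the probability measure $c_1(\overline L)^d/\widetilde L^d$.
\end{enumerate}
\end{thm}

A sequence of slopes may converge to an irrational direction, so we need to apply
this to real combinations of curves.

\begin{lem}\label{lem:equi}
Let $\theta_1,\dots,\theta_d\in H_\R$, and suppose that
$\Omega=\omega_{\theta_1}\wedge\dots\wedge\omega_{\theta_d}$ is not identically
zero on $Y^\circ$.
\begin{enumerate}
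\item There are $\epsilon,C>0$ such that $\sum_ih_x(\theta_i)\ge\epsilon h(x)-C$
for all algebraic $x$ in a nonempty Zariski open subset of $Y$.
\item If $x_k$ is generic and $h_{x_k}(\theta_i)\to0$ for each $i$, then the orbits
of $x_k$ converge weakly to a probability measure $\mu$ on $Y^\circ(\C)$ which
gives no mass to proper analytic subsets. Where $\Omega\ne0$, it is a positive
constant times the measure
$$|\im\omega_{\theta_1}\wedge\dots\wedge\im\omega_{\theta_d}|
\quad\text{on}\quad
\{\log|\chi_{\theta_1}|=\dots=\log|\chi_{\theta_d}|=0\}.$$
\end{enumerate}
\end{lem}

\begin{proof}
The functions $\chi_\gamma$ map $Y^\circ$ to the split torus with character group
$H$. On $\mathbb P^1_\Z$, take the divisor $[0]+[\infty]$ with Green function
$\bigl|\log|z|\bigr|$. It is nef, has self--intersection zero, and its height
function is twice the Weil height. Its pullback by a character $\gamma\ne0$ is a
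nef model divisor $\overline D_\gamma$ on the torus over $\Z$, supported on the
boundary; put $\overline D_0=0$. On a normal model to which the characters extend,
comparison of orders of zeros and poles, and of Green functions, gives
$$\overline D_{q\gamma}=|q|\,\overline D_\gamma,\qquad
\overline D_{\gamma+\gamma'}\le\overline D_\gamma+\overline D_{\gamma'}.$$
Hence $\gamma\mapsto\overline D_\gamma$ extends to $H\otimes\Q$ and is Lipschitz for
the boundary topology of \cite{YZ}. It therefore extends to $H_\R$, with values in
the nef adelic divisors. Let $\overline L$ be the pullback of
$\sum_i\overline D_{\theta_i}$ to $Y^\circ$. Its height function is a positive
multiple of $\sum_ih_x(\theta_i)$.

For each positive integer $q$ choose $\gamma_i^q\in H$ with
$\gamma_i^q/q\to\theta_i$, and let
$\phi_q=(\chi_{\gamma_1^q},\dots,\chi_{\gamma_d^q}):Y^\circ\to(\mathbb P^1)^d$.
Intersection numbers of $\overline L$ are limits of those of its approximations,
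which are pulled back by $\phi_q$. Thus
$$\overline L^{d+1}=0,\qquad
\widetilde L^d=2^d\,d!\,\lim_{q\to\infty}q^{-d}\deg\phi_q .$$
To bound $\deg\phi_q$ from below, take a point $y$ where $\Omega\ne0$. Near $y$,
let $w^q$ be the map to $\C^d$ with $w^q(y)=0$ and
$dw^q_i=\omega_{\gamma_i^q}/q$. These maps converge to a local biholomorphism. So
for large $q$ they are biholomorphic on a fixed neighborhood of $y$, with image
containing a fixed polydisc. The points where $w^q\in(2\pi i/q)\Z^d$ are regular
points in one fiber of $\phi_q$, and their number is at least a positive constant
times $q^d$. Hence $\widetilde L^d>0$.

Now Theorem \ref{thm:YZ} applies. For the first assertion, take $\overline L'$ to
be the sum of the $\overline D_\gamma$ over a basis of $H$. In the second, $\mu$ is
proportional to the Monge--Amp\`ere measure of the continuous plurisubharmonic
function $\sum_i\bigl|\log|\chi_{\theta_i}|\bigr|$. Such a measure gives no mass to
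proper analytic subsets \cite{BT}. Where $\Omega\ne0$ there are local coordinates
with $\re w_i=\log|\chi_{\theta_i}|$, and $(dd^c\sum_i|\re w_i|)^d$ is a constant
times Lebesgue measure on $i\R^d$.
\end{proof}

\subsection{Subvarieties with many surgeries}

We need to allow Galois conjugates of surgeries as well as surgeries.

\begin{defn}
A sequence $(s^k,x_k)$ is {\em admissible} if each $s_j^k$ is a slope whose length
tends to infinity with $k$, the points $x_k\in U-\{x_0\}$ converge to $x_0$, and
$\chi_{s_j^k}(x_k)=1$ for all $j$ and $k$.
\end{defn}

These equations cut out $x_k$ transversely, so $x_k$ is algebraic. Take a minimal
closed subvariety $Y\subset X$ over $\Qbar$ which contains infinitely many terms,
and discard the other terms. Then $Y$ is irreducible of dimension $d\ge1$, it
contains $x_0$, and the sequence is generic in $Y$. Pass to a further subsequence
so that $s_j^k/|s_j^k|$ converges to some $\theta_j$. Put
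$$R=\{\gamma\in H:\chi_\gamma\text{ is constant on }Y\},\qquad R_\R=R\otimes\R.$$
Since $x_0\in Y$, these constants are all $1$.

The first step of the next proof is in the spirit of Habegger's bounded height
theorem \cite{Hab}, which Jeon applied to Dehn surgery. The second step compares
two formulas for one limit measure. That idea goes back to Ullmo \cite{Ul} and
Zhang \cite{Zh}, and was used with real coefficients, on curves, by DeMarco and
Mavraki \cite{DM}.

\begin{lem}\label{lem:rank}
The heights $h(x_k)$ are bounded, and $h_{x_k}(\theta_j)\to0$ for every $j$. For
large $k$, the group $\{\gamma\in H:\chi_\gamma(x_k)=1\}$ has rank at most $d$
modulo $R$.
\end{lem}

\begin{proof}
The forms $\omega_{\theta_1},\dots,\omega_{\theta_n}$ span the cotangent space at
every point of $U$, and $U$ meets $Y^\circ$. So we may number them so that
$\Omega=\omega_{\theta_1}\wedge\dots\wedge\omega_{\theta_d}$ is not identically zero
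on $Y^\circ$. Since $h_{x_k}(s_j^k)=0$, we have
$$h_{x_k}(\theta_j)\le\bigl|\theta_j-s_j^k/|s_j^k|\bigr|\,h(x_k)=o(1)\,h(x_k).$$
With Lemma \ref{lem:equi}(1), this proves the first two claims. By
Lemma \ref{lem:equi}(2), the orbits converge to a measure $\mu$.

Let $\Theta$ be the subspace of all $\theta\in H_\R$ with $h_{x_k}(\theta)\to0$. We
claim that it is spanned by $\theta_1,\dots,\theta_d$ and $R_\R$. Given
$\theta\in\Theta$, write $\omega_\theta=\sum_{i\le d}f_i\,\omega_{\theta_i}$ on $Y$,
where the $f_i$ are rational functions over $\C$. Suppose $f_i$ is not zero. Then
Lemma \ref{lem:equi}(2) also applies with $\theta$ in place of $\theta_i$, and gives
a second formula for $\mu$. Choose a point of the support of $\mu$ at which neither
$\Omega$ nor $f_i$ vanishes. Near it, take holomorphic functions $w_1,\dots,w_d$ and
$w$ whose real parts are $\log|\chi_{\theta_1}|,\dots,\log|\chi_{\theta_d}|$ and
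$\log|\chi_\theta|$. The first $d$ are coordinates, in which the support of $\mu$ is
$i\R^d$. Comparing supports in the two formulas shows that $\re w=0$ on $i\R^d$, so
that $f_i=\partial w/\partial w_i$ is real there. Comparing densities shows that
$|f_i|$ is constant there. By the identity theorem, $f_i$ is a real constant.

Thus $\gamma=\theta-\sum f_i\theta_i$ is an element of $H_\R$ with
$\omega_\gamma=0$ on $Y$. Residues along the boundary divisors of a normal projective
model of $Y$ define a homomorphism from $H$ to a free abelian group, with kernel $R$.
Tensoring with $\R$ shows that $\gamma\in R_\R$. This proves the claim.

The seminorms $h_{x_k}$ descend to $H_\R/R_\R$, where they are uniformly bounded. If
the rank in the statement exceeded $d$ for infinitely many $k$, then for these $k$ the
seminorm $h_{x_k}$ would vanish on an orthonormal frame of $d+1$ vectors in
$H_\R/R_\R$. Pass to a subsequence along which the frames converge. The limit frame
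lies in $\Theta/R_\R$, where $\Theta$ is formed for this subsequence. This contradicts
the claim, which applies to the subsequence as well.
\end{proof}

We now combine this bound with the complex structure $(*)$. Given maps $A_j$ for a
block $B$, write $a\otimes\sigma=\sum_{j\in B}a_jA_j\sigma$ for $a\in\Q^B$ and
$\sigma\in\R^2$.

\begin{prop}\label{prop:main}
After passing to a subsequence, there are a partition of the chosen cusps into blocks
and maps $A_j$, as in the definition of a diagonal family, such that
$s_j^k=A_j\sigma_B^k$ for $j\in B$. There are also subspaces $E_B\subset\Q^B$, with
orthogonal complements $F_B$, which have the following properties.
\begin{enumerate}
\item If $a\in E_B$ and $\sigma\in\R^2$, then $a\otimes\sigma\in R_\R$. If $B$ has
more than one element, then $E_B\ne0$.
\item There is a neighborhood $U'$ of $x_0$ such that, for every choice of nonzero
vectors $\sigma_B\in\R^2$,
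$$Y\cap U'=\bigl\{x\in U':
\bigl(\ell_{A_j\sigma_B}(x)\bigr)_{j\in B}\in F_B\otimes\C\text{ for all }B\bigr\}.$$
\item The orbits of $x_k$ converge weakly to a probability measure $\mu$. For certain
nonzero vectors $\theta_B\in\R^2$, its support near $x_0$ is
$$\bigl\{x:\bigl(\ell_{A_j\theta_B}(x)\bigr)_{j\in B}\in i(F_B\otimes\R)
\text{ for all }B\bigr\}.$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $S_k$ be the intersection of $R\otimes\Q$ with the rational span of
$s_1^k,\dots,s_n^k$. By Lemma \ref{lem:rank} we may assume $\dim S_k\ge n-d$ for all
$k$. The vectors $s_j^k$ form a complex basis of $H_\R=T_{x_0}^*X$, so a rational basis
of $S_k$ is independent over $\C$. Therefore the equations $\ell_\gamma=0$ for
$\gamma\in S_k$ define a smooth germ at $x_0$ of dimension $n-\dim S_k\le d$. This germ
contains the germ of $Y$, since $\chi_\gamma=1$ on $Y$ for $\gamma\in R$. So the two
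germs are equal. Hence $Y$ is smooth at $x_0$, and its conormal space $N\subset H_\R$
is the complex span of $S_k$, {\em for every} $k$.

Call a set $C$ of indices a {\em circuit} if it is minimal among the supports of nonzero
vectors of $N$. The vectors of $N$ supported in a circuit $C$ form a complex line $N_C$,
and these lines span $N$. In the basis $s_1^k,\dots,s_n^k$ the subspace $N$ is defined
over $\Q$, and so is $N_C$. Thus $N_C$ contains a vector
$$r_k=\sum_{j\in C}a_j^k\,s_j^k\in S_k$$
whose coefficients are nonzero rational numbers. For a fixed $j$, the primitive vectors
$s_j^k$ are not all parallel. So two of the $r_k$ span $N_C$ over $\R$. It follows that
$N_C$ is a real plane spanned by elements of $R$. In particular $N\subset R_\R$.

For $j\in C$, the projection $N_C\to H_j\otimes\R$ is an isomorphism which is both
complex linear and rational. So for $i,j\in C$ there is a rational
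orientation--preserving similarity $T$, independent of $k$, with $Ts_i^k=t_ks_j^k$ for
some $t_k\in\Q$. Choose a positive integer $q$ such that $qT$ and $qT^{-1}$ are integral.
Since slopes are primitive, $qt_k$ and $q/t_k$ are integers. Thus $t_k$ takes finitely
many values. After passing to a subsequence and rescaling $T$, we have $Ts_i^k=s_j^k$.

Let the blocks be the classes of the equivalence relation generated by lying in a common
circuit. In each block, identify one of the $H_j\otimes\Q$ with $\Q^2$ by an oriented
basis, and obtain the other $A_j$ by composing maps $T$. Then $s_j^k=A_j\sigma_B^k$. All
the $A_j$ in a block induce the same complex structure on $\R^2$, so
$N_C=\C\,r_k=a^k\otimes\R^2$. Let $E_B$ be the span of the vectors $a^k$, as $C$ runs over
the circuits in $B$. Then $N=\bigoplus_BE_B\otimes\R^2$. This proves (1), and shows that
$\sum_B\dim E_B=n-d$.

For (2) we may take the $\sigma_B$ to be unit vectors. Let $a$ run over bases of the $E_B$.
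The resulting $n-d$ functions $\ell_{a\otimes\sigma_B}$ vanish on $Y$ near $x_0$, and their
differentials at $x_0$ form a complex basis of $N$. Choose coordinates $(y,z)$ in which $Y$
is $\{z=0\}$. The vector of these functions can be written $G_\sigma(y,z)\,z$, where the
square matrix $G_\sigma$ depends continuously on the $\sigma_B$ and is invertible at $x_0$.
By compactness it is invertible on one neighborhood $U'$ for all unit vectors $\sigma_B$.
This proves (2).

For (3), let $\theta_B=\lim\sigma_B^k/|\sigma_B^k|$. Then $A_j\theta_B$ is a multiple of
$\theta_j$, so $h_{x_k}(A_j\theta_B)\to0$. The functions $w_j=\ell_{A_j\theta_B}$ are
coordinates on $X$ at $x_0$, and by (2) they identify $Y$ with the complexification of
$F=\bigoplus F_B$. Choose $d$ of them which are coordinates on $F$, and apply
Lemma \ref{lem:equi}(2).
\end{proof}

\begin{lem}\label{lem:family}
Every sequence of long surgeries has a subsequence $s^k$ which lies in a diagonal family
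$\D$ such that $x(s)$ is in the Zariski closure of $\{x(s^k)\}$ for all $s\in\D$.
\end{lem}

\begin{proof}
Pass to a subsequence in which each entry is either constant or a slope tending to infinity,
and freeze the constant entries. If all are frozen we are done. Otherwise $(s^k,x(s^k))$ is
admissible for the partially filled manifold. Proposition \ref{prop:main} gives a subvariety
$Y$ and a diagonal family $\D$. Apply part (2) with $\sigma_B=\sigma_B^k$ to the point
$x(s^k)\in Y$. Since each $\ell_{s_j^k}$ equals $2\pi i$ there, we find
\begin{equation}\label{eq:one}
(1,\dots,1)\in F_B\quad\text{for every block }B.
\end{equation}
Now let $s_j=A_j\sigma_B$ for arbitrary real vectors $\sigma_B$. If they are long enough that
$x(s)\in U'$, then (2) and \eqref{eq:one} show that $x(s)\in Y$. The vectors $\sigma_B$ for
which all the $A_j\sigma_B$ are long form the complement of a compact star--shaped subset of
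the plane, which is connected. By real analyticity, $x(s)$ lies in the closure of $Y$ for all
of them.
\end{proof}

\section{Coincidences}

\subsection{Cusp shapes}

\begin{proof}[Proof of Theorem \ref{thm:A}]
List the diagonal families $\D_1,\D_2,\dots$ all of whose members satisfy the condition. If no
finite number of them contained all the solutions, we could choose a solution
$s^k\notin\D_1\cup\dots\cup\D_k$ for each $k$. The condition is Zariski closed, so by
Lemma \ref{lem:family} a subsequence lies in a family on the list. This is a contradiction.
\end{proof}

The marked shapes of $c_0$ lie in a compact subset of the upper half plane. So only finitely
many changes of marking can identify two of them, and equality of unmarked shapes is an
algebraic condition.

\begin{proof}[Proof of Corollary \ref{cor:iso}]
By Theorem \ref{thm:A}, infinitely many terms $s^k$ lie in one diagonal family along which the
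shape is constant, and this family has no frozen cusp. If $c_j$ is commensurable with no other
chosen cusp, it is a block by itself. We may then replace $s_j^k$ by any fixed long slope without
leaving the family. Letting $k\to\infty$ shows that $c_0$ is isolated from $c_j$. If every cusp
is a block by itself, we may replace any set of entries in this way.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shape}]
By J\o rgensen--Thurston it suffices to treat the long surgeries on one manifold $M$ of volume at
most $V$, with one cusp $c_0$ left unchosen. Apply Theorem \ref{thm:A} to $M\sqcup M$. The pairs
$(s,s')$ which give $c_0$ the same shape form a union of some number $b$ of diagonal families.

Fix $s$. If no block of one of these families is contained in the second copy of $M$, the family
contains at most one pair $(s,s')$. Suppose instead that a block $B$ is contained in the second
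copy. The lattices $A_j^{-1}H_j$ for $j\in B$ are commensurable, so a finite index subgroup of
$SL(2,\Z)$ preserves them all. Applying it to $\sigma_B$ turns one pair $(s,s')$ in the family
into infinitely many.

Thus each shape is attained by at most $b$ long surgeries, or by infinitely many. Infinitely many
surgeries give infinitely many manifolds, since they have arbitrarily short core geodesics.
\end{proof}

\subsection{Fields}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose the theorem is false. List the proper diagonal families, and choose a long surgery $s^k$,
outside the first $k$ of them, for which the degree is at least $k$. Then each $s_j^k$ is
eventually a slope and tends to infinity. Moreover, for $i\ne j$, no fixed rational
orientation--preserving similarity takes $s_i^k$ to $s_j^k$ for infinitely many $k$.

Apply Proposition \ref{prop:main} to $x_k=x(s^k)$. Every block is a single cusp, so $Y=X$ by
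\eqref{eq:one}. Thus $x_k$ is generic in $X$, and its orbits $O_k$ converge to a measure whose
support contains $x_0$. The shape $\tau$ is a regular function on $X$ over $K$, so its fibers in
$O_k$ all have the same size
$$\nu_k=[K(x_k):K(\tau(x_k))].$$
The holonomy of $M(s^k)$ is conjugate into $PGL(2,K(x_k))$, so $k(M(s^k))\subset K(x_k)$. Hence
$\nu_k\to\infty$.

List the subvarieties $Z_1,Z_2,\dots$ of $X\times X$ which are defined over $\Qbar$ and have
dimension at most $n$. Choose open neighborhoods $U_p\subset U$ shrinking to $x_0$, and fix $p$.
There is a number $b$ such that each $y$ outside a proper subvariety of $X$ has at most $b$
partners $y'$ with $(y,y')\in Z_1\cup\dots\cup Z_p$. For large $k$, the orbit $O_k$ misses that
subvariety, and at least a fixed proportion $\delta>0$ of it lies in $U_p$. Some fiber of $\tau$
in $O_k$ then has at least $\delta\nu_k>b$ points in $U_p$. So we can find $k_p\to\infty$ and
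$$y_p,y_p'\in O_{k_p}\cap U_p\quad\text{with}\quad\tau(y_p)=\tau(y_p'),\quad
(y_p,y_p')\notin Z_1\cup\dots\cup Z_p.$$

The pairs $(y_p,y_p')$, with the slopes $(s^{k_p},s^{k_p})$, form an admissible sequence for
$M\sqcup M$. Apply Proposition \ref{prop:main} again, and call the resulting subvariety $Z$. Then
$\dim Z>n$, and $\tau(y)=\tau(y')$ on $Z$. The first projection $Z\to X$ is dominant, since
conjugates of a generic sequence are generic.

By the choice of $s^k$, a block can only join a cusp $c_j$ to its own copy. In that case the
similarity between them fixes non--parallel slopes, so it is the identity. Use part (2) of the
proposition with vectors $\sigma_B$ which correspond to the curves $m_j$. Near $(x_0,x_0)$ we get
$$Z=\{(u,u'):(u_j,u_j')\in P_j\text{ for }j=1,\dots,n\}$$
for some linear subspaces $P_j\subset\C^2$. By dominance, each $P_j$ projects onto the first
coordinate. Since $\dim Z>n$, some $P_j$ is all of $\C^2$. Therefore, starting from any small $u$,
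we can vary $u_j$ within $Z$ while keeping $u'$ and the other $u_i$ fixed. It follows that
$\partial\tau/\partial u_j=0$ identically. So $c_0$ is isolated from $c_j$, contrary to hypothesis.
\end{proof}

\begin{rmk}
The same choice of sequence shows that, outside finitely many proper diagonal families, $2\pi i$
and the complex lengths of the $n$ core geodesics are linearly independent over $\Q$. Indeed, here
$Y=X$ and $R=0$. A relation would give an element $\gamma$ outside the span of the slopes with
$\chi_\gamma(x_k)=1$, which Lemma \ref{lem:rank} forbids. Compare \cite{AJ}.
\end{rmk}

\subsection{Bloch invariants}

Let $D_2$ be the Bloch--Wigner dilogarithm. Let $V_i=\sum_aD_2(z_a)$, summed over the simplices of
$M_i$. This is a bounded continuous function on $X$, and the same formula defines it on the
conjugate variety $gX$, for each $g\in\Gal(\Qbar/\Q)$. For a closed component, let $V_i$ be the
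constant $D_2(g\beta(M_i))$ on $gX$. For $\lambda\in\R^r$ put $V_\lambda=\sum_i\lambda_iV_i$. We use
three standard facts.

\begin{itemize}
\item The simplex parameters at $x(s)$ represent the Bloch invariant of the filled manifold
\cite{NY}. Hence $V_i(gx(s))=D_2(g\beta(M_i(s)))$.
\item Let $\beta_1,\dots,\beta_r$ lie in the Bloch group of a number field. By Borel's theorem
(see \cite{NY}), the real vectors $\lambda$ with $\sum_i\lambda_iD_2(g\beta_i)=0$ for all $g$ are
exactly the real combinations of the rational linear relations among the $\beta_i$.
\item Put $\eta(\gamma,\gamma')=\log|\chi_\gamma|\,\im\omega_{\gamma'}
-\log|\chi_{\gamma'}|\,\im\omega_\gamma$. On every $gX$,
\begin{equation}\label{eq:dV}
dV_\lambda=\kappa\sum_{j=1}^n\lambda_{i(j)}\,\eta(m_j,l_j),
\end{equation}
where $\kappa\ne0$ is a universal constant. This follows from the symplectic relations of Neumann
and Zagier \cite{NZ,N92}, which apply to all solutions of the edge equations. Complete cusps and
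frozen cusps contribute zero.
\end{itemize}

\begin{lem}\label{lem:bloch}
Let $(s^k,\lambda^k)$ be a sequence of solutions of \eqref{eq:rel}. Pass to a subsequence and form
$\D$ as in Lemma \ref{lem:family}. Then there is a subspace $\Lambda\subset\Q^r$, containing
$\lambda^k$ for all large $k$, such that \eqref{eq:rel} and \eqref{eq:bal} hold for all $s\in\D$ and
$\lambda\in\Lambda$.
\end{lem}

\begin{proof}
If every cusp is frozen, let $\Lambda$ be the space of all relations. Otherwise replace $M$ by the
partially filled manifold, and use the notation of Proposition \ref{prop:main}. For
$\lambda\in\R^r$, define a symmetric form on $\R^B$ by
$$Q_\lambda(a,b)=\sum_{j\in B}\frac{\lambda_{i(j)}}{\det A_j}\,a_jb_j .$$
Let $\Lambda_1\subset\R^r$ consist of those $\lambda$ for which $Q_\lambda$ vanishes on every $F_B$.
Let $\Lambda_2$ consist of those for which $V_\lambda(gx_0)=0$ for all $g$. Both subspaces are defined
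over $\Q$, the second by Borel's theorem. Let $\Lambda$ be the set of rational points of
$\Lambda_1\cap\Lambda_2$. Equation \eqref{eq:bal} follows from \eqref{eq:one}.

We claim that if $\lambda\in\Lambda_1$, then $V_\lambda$ is constant on each $gY$. Let $m,l$ be the
standard basis of $\Q^2$, so that
$$\eta(m_j,l_j)=\eta(A_jm,A_jl)/\det A_j.$$
For $\gamma\in R$ we have $\chi_\gamma=1$ on $gY$. So by Proposition \ref{prop:main}(1), the vectors
$(\log|\chi_{A_j\sigma}|)_{j\in B}$ and $(\im\omega_{A_j\sigma})_{j\in B}$ take values in
$F_B\otimes\R$ along $gY$. The contribution of $B$ to \eqref{eq:dV} is a difference of two values of
$Q_\lambda$ on such vectors, and therefore vanishes. The smooth locus of $gY$ is connected and dense,
so the claim follows.

Hence for $\lambda\in\Lambda_1\cap\Lambda_2$, the function $V_\lambda$ vanishes on the closure of every
$gY$. By Borel's theorem, \eqref{eq:rel} holds on $\D\times\Lambda$.

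Suppose now that $\lambda^k\notin\Lambda$ for infinitely many $k$. Replace each such $\lambda^k$ by its
component orthogonal to $\Lambda_1\cap\Lambda_2$, scaled to have length one. We still have
\begin{equation}\label{eq:zero}
V_{\lambda^k}(gx_k)=0\quad\text{for all }g.
\end{equation}
Pass to a subsequence with $\lambda^k\to\lambda$. We obtain a contradiction by showing that the unit
vector $\lambda$ lies in $\Lambda_1\cap\Lambda_2$.

Every point in the support of $\mu$ is a limit of conjugates of the $x_k$. So \eqref{eq:zero} shows that
$V_\lambda$ vanishes on this support. Fix a block $B$ and a vector $a\in F_B$. By
Proposition \ref{prop:main}(3), the support contains the arc on which $\ell_{A_j\theta_B}=ita_j$ for
$j\in B$, with $t$ small and real, and the coordinates belonging to other blocks are zero. The maps $A_j$
induce one complex structure on $\R^2$, so along the arc
$$\ell_{A_jm}=\alpha a_jt+O(t^2),\qquad\ell_{A_jl}=\alpha'a_jt+O(t^2),$$
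where $\alpha$ and $\alpha'$ do not depend on $j\in B$ and are independent over $\R$. For the cusps outside
$B$, all the $\ell_\gamma$ are $O(t^2)$. Now \eqref{eq:dV} gives
$$0=\frac{dV_\lambda}{dt}=\kappa\,\im(\overline\alpha\alpha')\,Q_\lambda(a,a)\,t+O(t^2).$$
Thus $Q_\lambda(a,a)=0$ for all $a\in F_B$, and so $\lambda\in\Lambda_1$.

By the claim and \eqref{eq:zero}, for every $g$ we have
$$V_\lambda(gx_0)=V_\lambda(gx_k)=V_{\lambda-\lambda^k}(gx_k).$$
The right side tends to zero, because the $V_i$ are bounded. So $\lambda\in\Lambda_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
There are countably many pairs $(\D,\Lambda)$ on which \eqref{eq:rel} and \eqref{eq:bal} hold. By
Lemma \ref{lem:bloch}, every sequence of solutions of \eqref{eq:rel} has a subsequence in one of them. As in
the proof of Theorem \ref{thm:A}, finitely many of them contain all the solutions.
\end{proof}

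\begin{proof}[Proof of Corollary \ref{cor:sc}]
Among the manifolds of volume at most $V$ whose classes lie in the subspace, choose $N_1,\dots,N_t$, with
$t\le r$, whose classes span those of the rest. For any such manifold $N$ there is a relation
$$\beta(N)+\beta(\overline N)
+\sum_{i=1}^t\lambda_i\bigl(\beta(N_i)+\beta(\overline N_i)\bigr)=0.$$
Fix a description of each manifold of volume at most $V$ as a long surgery on a member of a finite list. The
relation then belongs to a pair $(\D,\Lambda)$ given by Theorem \ref{thm:B} for a disjoint union of $2t+2$
members of the list. The number of possible unions and pairs is bounded in terms of $V$ and $r$.

Both $N$ and $\overline N$ have coefficient $1$. By \eqref{eq:bal}, a block which contains a cusp filled in $N$
must therefore also contain a cusp filled in some $N_i$ or $\overline N_i$. So the union, the family $\D$ and
the surgeries giving the $N_i$ and $\overline N_i$ determine the surgery giving $N$.
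\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:one}]
Suppose there are counterexamples with $L\to\infty$. View them as surgeries on $r$ copies of $M$, together with
one more copy which has no chosen cusp, and apply Lemma \ref{lem:bloch}. Since $\beta(M)\ne0$, each relation
involves a filled manifold. By \eqref{eq:bal}, some block $B$ has more than one element, so $E_B\ne0$. Take a
nonzero $a\in E_B$ with minimal support $C$. By \eqref{eq:one} we have $\sum a_j=0$, so $|C|\ge2$. By minimality,
the projection of $F_B$ to $\Q^C$ is the hyperplane orthogonal to $a$.

On the deformation curve of the $j$th copy, $y_j=\ell_{A_jm}$ is a coordinate; write $\ell_{A_jl}=f_j(y_j)$. The
function $f_j$ is not linear. Otherwise $\omega_{A_jl}$ would be a non--real multiple of $\omega_{A_jm}$, whereas
both forms have rational residues, not all zero. Proposition \ref{prop:main}(2), used once with $\sigma_B=m$ and
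once with $\sigma_B=l$, shows that near the origin
$$\sum_{j\in C}a_jy_j=0\quad\Longrightarrow\quad\sum_{j\in C}a_jf_j(y_j)=0.$$
Differentiating along this hyperplane gives $f_i'(y_i)=f_j'(y_j)$ for $i,j\in C$. If $|C|\ge3$, then $y_i$ and $y_j$
vary independently, and $f_j$ is linear. So $C=\{i,j\}$, $a_i=-a_j$ and $f_i=f_j$.

Let $H_0$ be the first homology of the chosen cusp of $M$, and let $\Gamma\subset\operatorname{Hom}(H_0,\C)$ be the
germ of curve traced out by the maps $\gamma\mapsto\ell_\gamma(x)$. The rational similarity $A=A_iA_j^{-1}$ takes
$s_j$ to $s_i$, and since $f_i=f_j$ its transpose preserves $\Gamma$. Say $A$ is multiplication by $\zeta\in\C$. Its
transpose acts by $\zeta$ on the tangent line of $\Gamma$ and by $\overline\zeta$ on the conjugate line. With these
lines as axes, $\Gamma$ is the graph of a series $by^e+\cdots$ with $b\ne0$ and $e\ge2$. Hence
$\overline\zeta=\zeta^e$, and $\zeta$ is a root of unity.

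If $\zeta=\pm1$, then $s_i$ and $s_j$ are parallel. Otherwise $\zeta$ has order $3$, $4$ or $6$. The shape of the cusp
is the slope of an eigenline of the transpose of $A$, so it lies in $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$. Both
alternatives were excluded.
\end{proof}

\end{document}
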